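\documentclass[10pt, a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\kod}{\operatorname{kod}}

\begin{document}

\title[Homotopy fiber bundles of general type]
{Manifolds of general type with Abelian fundamental group and homotopically finite universal covering}
\author{Claude}
\date{Autonomous unpublished manuscript}


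\begin{abstract}
We prove that every complex projective manifold $B$ is the target of a morphism
$X\to B$ which is a homotopy fiber bundle with simply connected fibers and whose
total space is a projective manifold of general type. In particular, every Abelian
variety is the Albanese variety of a manifold of general type with free Abelian
fundamental group whose universal covering has the homotopy type of a closed manifold.
The finiteness condition on universal coverings proposed by Koll\'ar and Pardon therefore
does not imply the bound on the Kodaira dimension that holds for smooth morphisms onto
Abelian varieties. The construction uses fourfolds of general type carrying acyclic
local systems of rank one.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The subject of this article is the Kodaira dimension of a projective manifold that
is topologically indistinguishable from a smooth family over an Abelian variety.
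For actual smooth families the Kodaira dimension is severely restricted.
E.~Viehweg and K.~Zuo showed that a morphism from a manifold of general type onto an
elliptic curve has a singular fiber, and that a morphism onto $\PP^1$ has at least three
\cite{VZ}. For Abelian varieties of any dimension one has

\begin{theorem}[Popa--Schnell \cite{PS}]\label{thm:PS}
If a projective manifold $X$ admits a smooth morphism onto an Abelian variety of
dimension $q$, then
\begin{equation}\label{eq:bound}
\kod(X)\leq \dim X-q.
\end{equation}
\end{theorem}

Such morphisms arise in the study of universal coverings. Assuming the abundance
conjecture, B.~Claudon, A.~H\"oring and J.~Koll\'ar proved that a projective manifold with
quasi-projective universal covering is, up to a finite \'etale covering, a fiber bundle over
an Abelian variety \cite{CHK}. J.~Koll\'ar and J.~Pardon asked what remains true when the
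universal covering $\tilde X$ is only assumed to be {\sl homotopically finite}, that is,
homotopy equivalent to a finite CW complex (\cite[Question 27]{KP}, see also \cite{FK}).
When $\pi_1(X)\cong\Z^{2q}$ the expected conclusion was that the Albanese morphism is
smooth, and this would imply~\eqref{eq:bound}.

Smoothness has recently been disproved by M.~Corr\^ea, J.~Koll\'ar, S.~Schreieder and
B.~Wang (cf.\ also \cite{CK} and \cite{SW}). The notion of homotopy fiber bundle is recalled in
Definition~\ref{def:hfb}.

\begin{theorem}[Corr\^ea--Koll\'ar--Schreieder--Wang \cite{CKSW}]\label{thm:CKSW}
There is a morphism from a projective manifold onto an elliptic curve which is a homotopy fiber
bundle with simply connected fibers and is not smooth.
\end{theorem}

These examples are blow-ups of manifolds that are smooth over the elliptic curve, so they
still satisfy~\eqref{eq:bound}. They leave undecided the birational content of the problem.

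\begin{question}\label{q:main}
Let $X$ be a projective manifold with $\pi_1(X)\cong \Z^{2q}$, $q>0$, and with homotopically
finite universal covering. Does $X$ satisfy~\eqref{eq:bound}? Can $X$ be of general type?
\end{question}

We answer this question by showing that $X$ can be of general type. The construction works
over any base.

\begin{theorem}\label{thm:main}
Let $B$ be a projective manifold of positive dimension. There are a projective manifold $X$ of
general type, of dimension $\dim B+74$, and a morphism $g\colon X\to B$ which is a homotopy
fiber bundle with simply connected fibers.\end{theorem}

\begin{corollary}\label{cor:main}
Let $A$ be an Abelian variety of dimension $q>0$. There is a projective manifold $X$ of general type
with $\operatorname{Alb}(X)\cong A$ and $\pi_1(X)\cong\Z^{2q}$ whose universal covering is homotopy
equivalent to a simply connected projective manifold $F$. If $q=1$ then $X$ is a $C^\infty$ fiber
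bundle over $S^1\times S^1$ with fiber $F$, and $\tilde X$ is diffeomorphic to $F\times\mathbb R^2$.
\end{corollary}

Thus neither Theorem~\ref{thm:PS} nor the theorem of Viehweg and Zuo extends from smooth
morphisms to homotopy fiber bundles. It is asked in \cite{CKSW} whether a manifold of general type can
fiber over the circle, and the case $q=1$ provides such manifolds as a by-product. Fibering over the
circle is a weaker property: it involves a single class in $H^1(X,\mathbb R)$ and it puts no
restriction on the fundamental group of the fiber.

\smallskip

We outline the proof. In \cite{CK} and \cite{CKSW} the vanishing cycles of a singularity such as
$x^2+y^3$ are removed from cohomology by multiplying by an Abelian variety and dividing by a
cyclic group that acts on it by translations. A similar quotient appears in \cite{DJL}. We borrow this
device, as well as the use of coprime exponents to control integral cohomology. It has two
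drawbacks for our purpose. The Abelian variety lowers the Kodaira dimension, and it contributes an
infinite group to $\pi_1$. The blow-up that removes this group in \cite{CKSW} cannot raise
the Kodaira dimension.

We first replace the Abelian variety by fourfolds of general type (Section~\ref{sec:fourfolds}).
For $p=2$ and $p=3$ we construct such a fourfold with a free action of $\Z/p$ that is trivial on
cohomology modulo every prime different from $p$. These fourfolds resolve quotients of products of curves, in the
spirit of the varieties with $\chi(\mc O)=0$ of Ein and Lazarsfeld \cite{EL} and of
Chen, Debarre and Jiang \cite{CDJ}, and of the singular rational cohomology tori of \cite{DJL}. The
groups are chosen so that the resolution adds no twisted cohomology. Next we let sixteen of these fourfolds
degenerate, one at a time, over a projective line, which kills their fundamental groups
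(Section~\ref{sec:model}). Finally, we attach them to sixteen hyperplanes of $\C^9$ that are moved by
translations depending on a point of $B$ (Section~\ref{sec:fibration}). There are enough hyperplanes to make the
total space of general type (Section~\ref{sec:kodaira}), and few enough for those of either exponent to absorb
the translations.

The dimension $74$ is what the method gives, and we do not claim that it is optimal. By \cite{HS},
a manifold of general type as in Question~\ref{q:main} has dimension at least four. We do not know whether it
can have ample canonical bundle.

All varieties are defined over $\C$, and manifolds are connected. We write $\mu_m$ for the
group of $m$-th roots of unity and $\F_\ell$ for the field with $\ell$ elements. Local systems have
finite rank.

\section{Finite quotients and homotopy fiber bundles}\label{sec:prel}

We collect here the general facts that are needed later.
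By the {\sl canonical resolution} of a variety we mean the functorial one of
\cite[Theorem 3.36]{Kol07}. It is a projective morphism, it is an isomorphism over the smooth locus, and it
commutes with smooth morphisms. Actions of algebraic groups lift to it.

\begin{theorem}\label{thm:standard}
\begin{enumerate}[\rm (a)]
\item {\rm (Armstrong \cite{Arm})} Let a group $G$ act properly discontinuously on a simply connected
manifold $Y$. Then $\pi_1(Y/G)$ is the quotient of $G$ by the subgroup generated by the elements
with a fixed point.
\item {\rm (Koll\'ar \cite[Theorem 7.8]{Kol93})} A resolution of a complex space with quotient
singularities induces an isomorphism of fundamental groups.
\item {\rm (Reid--Tai, cf.\ \cite{Reid})} Let $G\subset \operatorname{GL}(n,\C)$ be a finite group in which
every element other than the identity has age at least $1$. Then $G$ contains no reflection and $\C^n/G$
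has canonical singularities.
\end{enumerate}
\end{theorem}

Here the age of an element with eigenvalues $e^{2\pi i\theta_k}$, $0\le\theta_k<1$, is $\sum\theta_k$.
By (a), if a finite group $G$ fixes a point of a manifold $Y$ then $\pi_1(Y)\to\pi_1(Y/G)$ is onto.
We use (c) as follows. Let a finite group $G$ act on a projective manifold $Y$ of general type, and assume that
every non-trivial element has age at least $1$ at each of its fixed points. Then the invariant pluricanonical forms
of $Y$ descend to any resolution of $Y/G$, so such a resolution is of general type.

\begin{lemma}\label{lem:constant}
Let $\mu_p$, with $p$ prime, act on a projective manifold $Y$ with fixed locus $Z$. Let
$\pi\colon V\to Y/\mu_p$ be the canonical resolution and let $\Bbbk$ be a field. For $i>0$ the sheaf
$R^i\pi_*\Bbbk$ is supported on $Z$ and is constant on each component of $Z$.
\end{lemma}

\begin{proof}
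We work near one component of $Z$, of codimension $e$, and still denote it by $Z$. Along $Z$ the quotient is \'etale
locally isomorphic to $Z\times(\C^e/\mu_p)$. By functoriality the resolution is locally a product too, so
$R^i\pi_*\Bbbk$ is a local system on $Z$.

The same applies to the equivariant deformation of $Y$ to the normal bundle $N$ of $Z$, and gives a local
system on $Z\times\C$. Hence we may replace $Y$ by $N$. The canonical resolution of $N/\mu_p$ is a
fiber bundle over $Z$ whose structure group is the centralizer of $\mu_p$ in $\operatorname{GL}(e,\C)$. This group
is connected, so the monodromy is trivial.
\end{proof}

\begin{lemma}\label{lem:pi1}
Let $f\colon Y\to U$ be a surjective holomorphic map of complex manifolds, with $U$ simply connected.
Assume that $f$ is a topological fiber bundle with connected fiber $\Phi$ over the complement of a
hypersurface $\Delta$, and that every component of $\Delta$ has a small transverse disc, centered at a smooth
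point of $\Delta$, which lifts to $Y$. Then $\pi_1(\Phi)\to\pi_1(Y)$ is onto.
\end{lemma}

\begin{proof}
The map $\pi_1(Y\setminus f^{-1}(\Delta))\to\pi_1(Y)$ is onto. Hence the image of $\pi_1(\Phi)$ is a normal
subgroup of $\pi_1(Y)$, and the corresponding quotient is a quotient of $\pi_1(U\setminus\Delta)$. The
latter group is normally generated by the boundaries of the given discs, and these lift to loops that are contractible
in $Y$.
\end{proof}

\begin{definition}[cf.\ \cite{CKSW}]\label{def:hfb}
A proper morphism $g\colon X\to B$ is a {\sl homotopy fiber bundle} if $B$ is covered by open sets
$U$ such that the inclusion $g^{-1}(b)\hookrightarrow g^{-1}(U)$ is a homotopy equivalence for each $b\in U$.
\end{definition}

\begin{lemma}\label{lem:criterion}
Let $g\colon X\to B$ be a morphism of projective manifolds with connected fibers. Assume that
\begin{enumerate}[\rm (i)]
\item $R^kg_*\F_\ell$ is a local system for each $k$ and each prime $\ell$,
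\item the general fiber of $g$ is simply connected,
\item $g$ has a holomorphic section in a neighborhood of each point of $B$.
\end{enumerate}
Then $g$ is a homotopy fiber bundle and all its fibers are simply connected.
\end{lemma}

\begin{proof}
Let $U\subset B$ be a small coordinate ball. By (ii), (iii) and Lemma~\ref{lem:pi1}, $g^{-1}(U)$ is simply
connected. A fiber $X_b$ is a retract of one of its neighborhoods, and hence of $g^{-1}(U')$ for a
small ball $U'$ around $b$. So $X_b$ is simply connected.

Let $b\in U$. By (i), proper base change and the Leray spectral sequence, the inclusion $X_b\hookrightarrow g^{-1}(U)$
is an isomorphism on cohomology modulo every prime. Both spaces have finitely generated homology, so it is an
isomorphism on integral homology. We conclude by Whitehead's theorem.
\end{proof}

\section{Fourfolds of general type with acyclic local systems}\label{sec:fourfolds}

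In this section $p$ is $2$ or $3$. Our goal is the following statement.

\begin{proposition}\label{prop:W}
There is a projective fourfold $W$ of general type with two commuting automorphisms $r$ and $c$ of order $p$ such that
\begin{enumerate}[\rm (i)]
\item $c$ has no fixed point and acts trivially on $H^*(W,\F_\ell)$ for each prime $\ell\neq p$,
\item if $a\not\equiv 0 \pmod p$ then $r^ac^b$ has fixed points, and its differential at each of them is
multiplication by $\zeta^a$, where $\zeta=e^{2\pi i/p}$,
\item $W/\langle r\rangle$ is simply connected.
\end{enumerate}
\end{proposition}

Let $E=\C/\Lambda$ be an elliptic curve on which multiplication by $\zeta$ defines an automorphism $\rho$.
Then $E/\langle\rho\rangle\cong\PP^1$. Choose a polynomial $f$ of degree $12$ with simple roots, none of which is a
branch point of $E\to\PP^1$, and let $\beta\subset E$ be the preimage of the set of roots. For $m\in\{2,3,4\}$ let
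$C^{(m)}\to E$ be the pull-back of the cyclic covering $y^m=f$ of $\PP^1$. It is a $\mu_m$-covering,
totally ramified over $\beta$ and \'etale elsewhere, and $C^{(m)}$ has genus at least $2$. We identify $\beta$
with its preimage in $C^{(m)}$. At these points $y$ is a local coordinate of $C^{(m)}$ and $y^m$ is a local coordinate
of $E$. The automorphism $\rho$ lifts to $C^{(m)}$ by acting trivially on $y$. This lift commutes with $\mu_m$
and fixes every point lying over a fixed point of $\rho$.

We define a product $\Pi=C_1\times C_2\times C_3\times C_4$ of such curves, and a subgroup
$G=\langle\sigma,\tau\rangle$ of the Galois group of $\Pi\to E^4$, as follows.
\begin{itemize}
\item If $p=3$, then $C_1=C_2=C_3=C_4=C^{(3)}$ and
$$\sigma=(\zeta,\zeta,\zeta,1),\qquad \tau=(1,\zeta,\zeta^2,\zeta).$$
\item If $p=2$, then $C_1=C_2=C^{(4)}$, $C_3=C_4=C^{(2)}$ and, with $i=\sqrt{-1}$,
$$\sigma=(i,i,-1,1),\qquad \tau=(1,-1,-1,-1).$$
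\end{itemize}
The order of $G$ is $9$ in the first case and $8$ in the second. By an {\sl axis of direction $j$} we mean a curve in $\Pi$,
or in $E^4$, along which the $j$-th coordinate varies while the other three are fixed points of $\beta$.

Let $\Bbbk$ be an algebraically closed field of characteristic different from $p$. A character
$\chi=(\chi_1,\dots,\chi_4)\colon\Lambda^4\to\Bbbk^*$ is called {\sl full} if no $\chi_j$ is trivial.
We denote by the same letter the corresponding local system on $E^4$ and its pull-backs. Recall that
$H^*(E,\chi_j)=0$ when $\chi_j$ is not trivial.

\begin{lemma}\label{lem:singular}
If $\chi$ is full then $H^*(\Pi,\chi)^G=0$.
\end{lemma}

\begin{proof}
By the K\"unneth formula, $H^*(\Pi,\chi)^G$ is the sum of the tensor products of eigenspaces
$\bigotimes_j H^*(C_j,\chi_j)_{a_j}$, where $(a_1,\dots,a_4)$ runs over the characters of the Galois group of
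$\Pi\to E^4$ that are trivial on $G$. If $a_j=0$ then the $j$-th factor is $H^*(E,\chi_j)=0$. So it suffices to see
that some $a_j$ always vanishes.

For $p=3$ the conditions are $a_1+a_2+a_3\equiv a_2+2a_3+a_4\equiv0 \pmod 3$. If $a_1,a_2,a_3$ are non-zero then the
first one forces $a_1=a_2=a_3$, and the second gives $a_4=0$.

For $p=2$ the conditions are $a_1+a_2+2a_3\equiv 0\pmod 4$ and $a_2+a_3+a_4\equiv0\pmod 2$. If $a_2,a_3,a_4$ are
non-zero then $a_3=a_4=1$ and $a_2=2$, so $a_1=0$.
\end{proof}

The point of this choice of $G$ is that the vanishing persists on a resolution.

\begin{proposition}\label{prop:V}
There is a $\rho$-equivariant projective resolution $V\to\Pi/G$, which is an isomorphism over $(E\setminus\beta)^4$,
such that
\begin{enumerate}[\rm (i)]
\item $H^*(V,\chi)=0$ for every full character $\chi$,
\item $V$ is of general type,
\item $V\to E^4$ induces an isomorphism of fundamental groups.
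\end{enumerate}
\end{proposition}

\begin{proof}
We first construct a resolution $Y$ of $\Pi/\langle\sigma\rangle$ on which $\tau$ acts, with the two properties
\begin{enumerate}[(a)]
\item $H^*(Y,\chi)^{\tau}=0$,
\item each component of the fixed locus of $\tau$ in $Y$ maps isomorphically onto an axis of $E^4$.
\end{enumerate}
The order of $G$ is invertible in $\Bbbk$, so the cohomology of a quotient is the invariant cohomology.
We use the blow-up formula with coefficients in $\chi$: blowing up an invariant smooth center $Z$ adds
shifted copies of $H^*(Z,\chi)$ to the cohomology, compatibly with the group action.

\smallskip
{\sl The case $p=3$.} The fixed locus of $\sigma$ is the union of the axes of direction $4$, and $\sigma$ acts on their normal
bundle by a scalar. After these axes are blown up $\sigma$ is a reflection, and we let $Y$ be the smooth quotient by $\sigma$.
The quotient of each center by $G$ is $E$, so (a) follows from Lemma~\ref{lem:singular}.

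The fixed locus of $\tau$ in $Y$ is the image of the fixed loci, in the blow-up, of
$$\tau=(1,\zeta,\zeta^2,\zeta),\qquad \tau\sigma^2=(\zeta^2,1,\zeta,\zeta),\qquad \tau\sigma=(\zeta,\zeta^2,1,\zeta).$$
In $\Pi$ these elements fix the axes of directions $1$, $2$ and $3$ respectively. Each of them has three distinct
eigenvalues on the first three coordinates. Hence, on the exceptional plane over a point of $\beta^4$, it fixes only the three
coordinate points, which lie on the strict transforms of those axes. So the fixed locus of $\tau$ in $Y$ is a union of curves
$C_j/\langle\sigma\rangle=E$ with $j\le3$. They are disjoint because a fixed locus is smooth. This proves (b).

\smallskip
{\sl The case $p=2$.} Blow up the fixed locus $\beta^2\times C_3\times C_4$ of $\sigma^2=(-1,-1,1,1)$ and divide by
$\sigma^2$. We obtain a manifold $Y_1$ on which $\sigma$ is an involution. The quotient by $G$ of each component of the
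center is $E\times E$, so $H^*(Y_1,\chi)^G=0$. Since $\sigma$ is a scalar on the first two coordinates, its fixed locus in $Y_1$
is a disjoint union of surfaces $\PP^1\times C_4$. Blow them up, divide by $\sigma$, and call $Y$ the resulting manifold.
We have $H^*(\PP^1\times C_4,\chi)^G=H^*(\PP^1,\Bbbk)\otimes H^*(E,\chi_4)=0$, which gives (a).

The fixed locus of $\tau$ in $Y$ lies over the fixed loci in $\Pi$ of
$$\tau=(1,-1,-1,-1),\qquad \tau\sigma^2=(-1,1,-1,-1),\qquad \tau\sigma^{\pm1}=(\pm i,\mp i,1,-1),$$
that is, over the axes of directions $1$, $2$ and $3$. We first look outside $\beta^4$. An axis of direction $1$ or $2$ gives
one fixed curve, birational to $C_j/\langle\sigma\rangle=E$. An axis of direction $3$ lies in the first center. Its preimage is an open
part of $\PP^1\times E$, on which $\tau$ acts by $\lambda\mapsto-\lambda$ with $\lambda=y_2/y_1$, so it gives two fixed curves
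birational to $E$. Over a neighborhood of a point of $\beta^4$ the manifold $Y$ is covered by the charts
$$\big(y_1^4,\ y_3/y_1^2,\ y_2/y_1,\ y_4\big),\qquad \big(y_3^2,\ y_1^2/y_3,\ y_2/y_1,\ y_4\big)$$
and by the two charts obtained by exchanging $y_1$ and $y_2$. In each of them $\tau$ acts as $(1,-1,-1,-1)$ and the first coordinate
is a local coordinate of $E$. Thus the fixed locus is the closure of the curves just found, and (b) holds.

\smallskip
In both cases let $\pi\colon V\to Y/\langle\tau\rangle$ be the canonical resolution. By (a), $\chi$ has no cohomology on
$Y/\langle\tau\rangle$. By (b) and Lemma~\ref{lem:constant}, for $k>0$ the sheaf $R^k\pi_*\chi$ is a direct sum of local systems
$\chi_j$ on copies of $E$, and it has no cohomology either. This proves (i). The diagonal automorphism $\rho$ commutes with $G$,
so it preserves all the centers and lifts to $V$.

In the coordinates $y_j$, every non-trivial element of $G$ has age $1$, $4/3$, $5/3$ or $2$ when $p=3$, and age $1$, $3/2$ or $2$
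when $p=2$. Now (ii) follows from Theorem~\ref{thm:standard}~(c).

Finally, $\pi_1(V)=\pi_1(\Pi/G)$ by Theorem~\ref{thm:standard}~(b). As $G$ fixes the points of $\beta^4$, this group is
generated by the mutually commuting images of the groups $\pi_1(C_j)$ of the four axes through one such point. Each of these
images factors through $\pi_1(C_j/G)=\Lambda$. We obtain a surjection $\Lambda^4\to\pi_1(V)$ whose composition with
$\pi_1(V)\to\pi_1(E^4)$ is the identity, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:W}]
The group $\Lambda/(\zeta-1)\Lambda$ is a non-zero $\F_p$-vector space, so there is a $\rho$-invariant
surjection $\epsilon\colon\Lambda\to\Z/p$. Let $\Lambda'\subset\Lambda^4$ be the kernel of
$(\lambda_j)\mapsto\sum\epsilon(\lambda_j)$. By Proposition~\ref{prop:V}~(iii), the universal covering of $V$ is
$\tilde V=V\times_{E^4}\C^4$, and $\Lambda^4\rtimes\langle\rho\rangle$ acts on it. Put $W=\tilde V/\Lambda'$.
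This is an \'etale covering of $V$ of degree $p$, hence of general type. Let $c$ generate its Galois group and let $r$ be induced by $\rho$.
They commute because $\epsilon$ is $\rho$-invariant.

Take $\Bbbk=\overline{\F}_\ell$. The non-trivial characters of $\Lambda^4/\Lambda'$ are full, so the corresponding
eigenspaces of $H^*(W,\Bbbk)$ vanish by Proposition~\ref{prop:V}~(i). This proves (i).

Let $(\lambda,\rho^a)\in\Lambda^4\rtimes\langle\rho\rangle$ with $a\not\equiv0$. It has exactly one fixed point in $\C^4$,
which projects to a fixed point of $\rho$ in $E^4$. Over such a point $V\to E^4$ is \'etale and $\rho$ fixes the fiber
pointwise. So $(\lambda,\rho^a)$ has fixed points in $\tilde V$, and its differential at each of them is $\zeta^a$. This
proves (ii). It also shows that $\Lambda'\rtimes\langle\rho\rangle$ is generated by elements with fixed points,
and (iii) follows from Theorem~\ref{thm:standard}~(a).
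\end{proof}

\section{A model fibration over an affine space}\label{sec:model}

We now combine sixteen of the above fourfolds into a quasi-projective manifold $T$. The fibration of
Theorem~\ref{thm:main} will be induced from a morphism $T\to\C^7$.

Set $p_j=2$ for $1\le j\le 8$ and $p_j=3$ for $9\le j\le16$. Put $d_j=6/p_j$ and $\zeta_j=e^{2\pi i/p_j}$.
Let $(W_j,r_j,c_j)$ be given by Proposition~\ref{prop:W} for the prime $p_j$. Choose pairwise disjoint sets
$\Sigma_j\subset\C\subset\PP^1$ of six points, and let $\Gamma_j\to\PP^1$ be the cyclic covering
$z^{p_j}=\prod_{s\in\Sigma_j}(t-s)$. It is branched exactly over $\Sigma_j$ and $\Gamma_j$ has genus at least $2$.
The group $\langle r_j,c_j\rangle\cong(\Z/p_j)^2$ acts on $W_j\times\Gamma_j\times\C$ by
\begin{equation}\label{eq:action}
r_j(w,z,x)=(r_jw,\ \zeta_jz,\ x),\qquad c_j(w,z,x)=(c_jw,\ z,\ \zeta_jx).
\end{equation}
Let $T_j$ be the canonical resolution of the quotient. With $u_j=x^{p_j}$ we obtain a projective morphism
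with connected fibers
$$(t,u_j)\colon T_j\longrightarrow\PP^1\times\C.$$
Over $\PP^1\setminus\Sigma_j$ the action \eqref{eq:action} is free, so there $T_j$ is the quotient itself and $t$ is a
submersion. The fiber of $(t,u_j)$ over a point with $t\notin\Sigma_j$ is $W_j$ if $u_j\ne0$, and its reduction is
$W_j/\langle c_j\rangle$ if $u_j=0$.

\begin{definition}
We denote by $T$ the fiber product $T_1\times_{\PP^1}\dots\times_{\PP^1}T_{16}$, and by $u\colon T\to\C^{16}$ the morphism
$(u_1,\dots,u_{16})$.
\end{definition}

Since the sets $\Sigma_j$ are disjoint, $T$ is a manifold. Its dimension is $1+5\cdot16=81$, and $u$ is projective with connected
fibers. Rescaling the sixteen coordinates $x$ defines an action of $(\C^*)^{16}$ on $T$. It shows that $u$ is a fiber bundle over
$(\C^*)^{16}$, whose fiber is a projective manifold that we denote by $S$.

Let $\alpha=(a_{ij})\colon\C^{16}\to\C^7$ be a linear map all of whose $7\times7$ minors are non-zero, and put
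$$h=\alpha\circ u\colon T\longrightarrow\C^7.$$
The next proposition is the main step of the construction.

\begin{proposition}\label{prop:locally_constant}
For each prime $\ell$ and each $k$, the sheaf $R^kh_!\F_\ell$ is a local system on $\C^7$.
\end{proposition}

\begin{proof}
Stratify $\PP^1$ by the points of $\bigcup\Sigma_j$ and their complement. Local systems are closed under kernels,
cokernels and extensions. By the exact sequence of cohomology with compact supports, it is therefore enough to prove the assertion
for the restriction of $h$ to $T_\Omega=t^{-1}(\Omega)$, where $\Omega$ is one stratum.

Choose $p\in\{2,3\}$ different from $\ell$. There are eight indices with $p_j=p$, and $\Omega$ meets at most one of the sets
$\Sigma_j$. So we can choose a set $J$ of seven indices with $p_j=p$ and $\Omega\cap\Sigma_j=\emptyset$.
For $j\in J$ let $T'_j$ be the part lying over $\Omega$ of
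$\big((W_j/\langle c_j\rangle)\times\Gamma_j\big)/\langle r_j\rangle$. There is a natural morphism
$$T_j|_\Omega\longrightarrow T'_j\times\C$$
over $\Omega\times\C$. On the fibers it is the covering $W_j\to W_j/\langle c_j\rangle$ when $u_j\ne0$, and a homeomorphism when $u_j=0$.
By Proposition~\ref{prop:W}~(i), it induces an isomorphism on the $\F_\ell$-cohomology of every fiber.

Let $T'$ be the fiber product over $\Omega$ of the spaces $T'_j$ for $j\in J$ and $T_j|_\Omega$ for $j\notin J$. We obtain
a morphism $T_\Omega\to T'\times\C^J$ between two spaces that are proper over $\Omega\times\C^{16}$. By the K\"unneth formula and
proper base change, it identifies the derived direct images of $\F_\ell$ on $\Omega\times\C^{16}$. In computing $Rh_!\F_\ell$ we may
thus replace $h|_{T_\Omega}$ by
$$T'\times\C^J\longrightarrow\C^7,\qquad \big(y,(u_j)_{j\in J}\big)\longmapsto
\sum_{j\in J}u_j\,\alpha(e_j)+\sum_{j\notin J}u_j(y)\,\alpha(e_j),$$
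where $(e_j)$ is the standard basis of $\C^{16}$. The vectors $\alpha(e_j)$ with $j\in J$ form a basis of $\C^7$. Hence this map is
isomorphic to the projection $T'\times\C^7\to\C^7$, and its direct images with compact supports are constant.
\end{proof}

The degenerations over the sets $\Sigma_j$ have been introduced for the sake of the next two lemmas.

\begin{lemma}\label{lem:S}
The manifold $S$ is simply connected.
\end{lemma}

\begin{proof}
Outside $\bigcup\Sigma_j$ the map $t\colon S\to\PP^1$ is a fiber bundle with fiber $\prod W_k$. Over a small disc centered at a point of
$\Sigma_j$ it has the form $N_j\times\prod_{k\ne j}W_k$, where $N_j$ is a resolution of $(W_j\times\mathbb D)/\langle r_j\rangle$
and $\mathbb D$ is a disc with coordinate $z$. A fixed point of $r_j$ in $W_j$ gives a local section of this quotient, and the section lifts to $N_j$ by
properness. By Lemma~\ref{lem:pi1}, $\pi_1(S)$ is generated by the images of the groups $\pi_1(W_j)$. The image of $\pi_1(W_j)$ factors through
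$$\pi_1(N_j)=\pi_1\big((W_j\times\mathbb D)/\langle r_j\rangle\big)=\pi_1(W_j/\langle r_j\rangle)=1.$$
Here we have used Theorem~\ref{thm:standard}~(b) and Proposition~\ref{prop:W}~(iii).
\end{proof}

\begin{lemma}\label{lem:fiber}
The general fiber of $h$ is simply connected.
\end{lemma}

\begin{proof}
A general fiber is a manifold of the form $u^{-1}(U)$, where $U\cong\C^9$ is a fiber of $\alpha$. By the assumption on the minors,
the equations $u_j=0$ define sixteen distinct hyperplanes of $U$. Over their complement $u$ is a fiber bundle with fiber $S$. In view of
Lemmas~\ref{lem:pi1} and \ref{lem:S}, it suffices to lift to $T$ a small disc in $U$ on which $u_j$ is a coordinate vanishing at the center
and on which the other $u_k$ do not vanish.

By Proposition~\ref{prop:W}~(ii), $r_jc_j$ fixes a point $w\in W_j$. Using the coordinate $z$ at a ramification point of $\Gamma_j$, consider the disc
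$$x\longmapsto(w,x,x)\in W_j\times\Gamma_j\times\C.$$
Replacing $x$ by $\zeta_jx$ amounts to applying $r_jc_j$. So this disc descends to a disc in the quotient parametrized by $u_j=x^{p_j}$.
Away from its center it lies over $\PP^1\setminus\Sigma_j$, hence it lifts to $T_j$. Along this lift $t$ stays close to a point of $\Sigma_j$.
For $k\neq j$, the map $(t,u_k)$ is a surjective submersion over $(\PP^1\setminus\Sigma_k)\times\C^*$, so we can also lift to $T_k$ with
the same function $t$ and the prescribed function $u_k$. Together these maps give the required lift to $T$.
\end{proof}

\section{Construction of the homotopy fiber bundle}\label{sec:fibration}

In this section we compactify $T$ and twist it over the given projective manifold $B$.

Let $\C^*$ act on $T$ by rescaling the coordinate $x$ of $T_j$ with weight $d_j$. Then all the functions $u_j$ have weight $6$.
View $\C^{16}$ as the open set $u_0\neq0$ of $\PP^{16}$. By Sumihiro's theorem \cite{Sum}, $T$ embeds equivariantly in a projective space.
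Taking the closure of the graph of $u$ and then its canonical resolution, we obtain a projective $\C^*$-manifold $\overline T\supset T$
and an equivariant morphism $\bar u\colon\overline T\to\PP^{16}$ extending $u$. Since $u$ is proper, $\bar u^{-1}(\C^{16})=T$.
The fibers of $\bar u$ are connected, because the general one is connected and $\PP^{16}$ is normal.

Choose an ample line bundle $M$ on $B$ such that $K_B\otimes M$ is nef and $L=M^{6}$ is very ample. Twisting $\bar u$ by the principal
$\C^*$-bundle of $M$ gives a morphism of projective manifolds over $B$
$$\mc T\longrightarrow\mc P,$$
where $\mc T\to B$ is a locally trivial bundle with fiber $\overline T$ and $\mc P$ is the bundle of lines in
$\mc O_B\oplus L^{\oplus16}$. The line bundle $H=\mc O_{\mc P}(1)\otimes L$ is generated by the sections $u_1,\dots,u_{16}$ and
$s\,u_0$, with $s\in H^0(B,L)$.

\begin{definition}\label{def:X}
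Choose a general matrix $\alpha=(a_{ij})$ and general sections $s_1,\dots,s_7$ of $L$. Let $D\subset\mc P$ be defined by the equations
\begin{equation}\label{eq:D}
\sum_{j=1}^{16}a_{ij}u_j=s_iu_0,\qquad i=1,\dots,7.
\end{equation}
We denote by $X\subset\mc T$ the preimage of $D$ and by $g\colon X\to B$ the projection.
\end{definition}

By Bertini's theorem $X$ is smooth, of dimension $\dim B+81-7=\dim B+74$. The variety $D$ is isomorphic to the $\PP^9$-bundle of lines in
$\mc O_B\oplus L^{\oplus9}$, and $X\to D$ has connected fibers. So $X$ and all the fibers of $g$ are connected.

\begin{proposition}\label{prop:hfb}
The morphism $g$ is a homotopy fiber bundle with simply connected fibers.
\end{proposition}

\begin{proof}
Let $X^\infty\subset X$ be the closed subset $u_0=0$ and let $X^\circ$ be its complement.
On $X^\infty$ the equations \eqref{eq:D} do not involve the sections $s_i$. Hence $X^\infty\to B$ is the locally trivial bundle associated
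with the non-empty $\C^*$-invariant subset $\{u_0=0,\ \alpha(u_1,\dots,u_{16})=0\}$ of $\overline T$. In particular $g$ has local sections near every
point of $B$.

Over an open set of $B$ on which $M$ is trivialized, $X^\circ\to B$ is the base change of $h\colon T\to\C^7$ by the map $(s_1,\dots,s_7)$.
Direct images with compact supports commute with base change, so the sheaves $R^k(g|_{X^\circ})_!\F_\ell$ are local systems by
Proposition~\ref{prop:locally_constant}. The exact sequence
$$\cdots\to R^k(g|_{X^\circ})_!\F_\ell\to R^kg_*\F_\ell\to R^k(g|_{X^\infty})_*\F_\ell\to R^{k+1}(g|_{X^\circ})_!\F_\ell\to\cdots$$
shows that $R^kg_*\F_\ell$ is a local system for each prime $\ell$.

Finally, a general fiber of $g$ is a manifold containing a general fiber of $h$ as a dense Zariski open set. It is simply connected by
Lemma~\ref{lem:fiber}. All the hypotheses of Lemma~\ref{lem:criterion} are thus satisfied.
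\end{proof}

\section{The Kodaira dimension of the total space}\label{sec:kodaira}

It remains to see that $X$ is of general type. We exhibit it birationally as a finite quotient of a product.

Let $w$ and $x_j$ be the fiber coordinates of $\mc O_B\oplus\bigoplus_jM^{d_j}$, and let $\mc Q\to B$ be the weighted projective bundle in which $w$ has
weight $1$ and $x_j$ has weight $d_j$. The formulas $u_0=w^6$ and $u_j=x_j^{p_j}$ identify $\mc P$ with the quotient of $\mc Q$ by the group
$K=\prod_j\mu_{p_j}$, whose $j$-th factor acts on $x_j$. Let $Q\subset\mc Q$ be the preimage of $D$.

\begin{lemma}\label{lem:Q}
The variety $Q$ is irreducible and its resolutions are of general type.
\end{lemma}

\begin{proof}
By Bertini's theorem, the equations $\sum a_{ij}x_j^{p_j}=s_iw^6$ define a smooth subvariety of the complement of the zero section in
$\mc O_B\oplus\bigoplus M^{d_j}$, and $Q$ is its quotient by $\C^*$. A non-trivial stabilizer is a group $\mu_p$ with $p\in\{2,3\}$. It occurs
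where $w$ and the eight coordinates $x_j$ with $p_j=p$ vanish. It acts non-trivially on these nine coordinates and leaves the equations invariant.
Its non-trivial elements therefore have nine non-trivial eigenvalues on the tangent space, and their age is at least $3$. So $Q$ is normal with
canonical singularities.

The Abelian covering $\nu\colon Q\to D$ has ramification index $p_j$ along $u_j=0$ and $6$ along $u_0=0$, and is \'etale elsewhere.
The inertia groups of the divisors $u_j=0$ generate $K$. Hence $Q$ is connected, and so irreducible.

We use additive notation for line bundles on $D$. The divisor $u_j=0$ has class $H$ for $j\ge1$, the divisor $u_0=0$ has class $H-L$, and
$K_D=K_B-9H-(H-L)$. By the Hurwitz formula, $K_Q$ is the pull-back by $\nu$ of
$$K_D+\Big(8\cdot\frac12+8\cdot\frac23\Big)H+\frac56(H-L)\ =\ (K_B+M)+\frac16H.$$
The bundle $K_B+M$ is nef. The bundle $H$ is big on $D$, since it maps $D$ birationally onto a cone over the image of $B$ by $|L|$.
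So $K_Q$ is big, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:general_type}
The manifold $X$ is of general type.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the fiber product of the curves $\Gamma_j$ over $\PP^1$. As the branch loci are disjoint, $\Gamma$ is a smooth connected curve, of
genus at least $2$, with Galois group $\prod\mu_{p_j}$ over $\PP^1$. Let $\hat Q$ be the canonical resolution of $Q$. By
Proposition~\ref{prop:W} and Lemma~\ref{lem:Q}, the manifold
$$Z=W_1\times\dots\times W_{16}\times\Gamma\times\hat Q$$
is of general type. The group $\mc G=\prod_j\langle r_j,c_j\rangle$ acts on $Z$ as in \eqref{eq:action}: the element $r_j$ acts on $W_j$ and on $\Gamma$,
and $c_j$ acts on $W_j$ and on $\hat Q$. By construction, $X$ and $Z/\mc G$ are isomorphic over the locus where $u_0\ne0$ and $t\notin\bigcup\Sigma_j$.
So they are birational.

Let $\prod r_j^{a_j}c_j^{b_j}$ be a non-trivial element of $\mc G$ with a fixed point in $Z$. For some $j$ the factor $r_j^{a_j}c_j^{b_j}$ is
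non-trivial, and it has a fixed point in $W_j$. Since $c_j$ acts freely, $a_j\not\equiv0\pmod{p_j}$. By Proposition~\ref{prop:W}~(ii), the element acts on the
four-dimensional tangent space of $W_j$ by a scalar of order $p_j$. Its age is therefore at least $4/3$. We conclude by
Theorem~\ref{thm:standard}~(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The morphism of Definition~\ref{def:X} has the required properties by Propositions~\ref{prop:hfb} and \ref{prop:general_type}.
\end{proof}

\section{Universal coverings}\label{sec:coverings}

We finally take an Abelian variety as the base.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $g\colon X\to A$ be the morphism constructed above for $B=A$, and let $F$ be a general fiber. The pull-back
$X\times_A\C^q\to\C^q$ has local sections and simply connected fibers, so its total space is simply connected by Lemma~\ref{lem:pi1}.
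It is therefore the universal covering $\tilde X$, and $g$ induces an isomorphism $\pi_1(X)\cong\pi_1(A)$. In particular $g$ is the
Albanese morphism of $X$.

Since $g$ is a homotopy fiber bundle, the sheaves $R^kg_*\Z$ are locally constant. By the Leray spectral sequence of $\tilde X\to\C^q$,
the inclusion $F\hookrightarrow\tilde X$ is an isomorphism on integral cohomology, and hence on integral homology. Both spaces are simply connected,
so it is a homotopy equivalence.

For $q=1$ we use \cite[Proposition 14]{CKSW}. It states that a proper holomorphic map from a complex manifold of dimension at least $4$
to a Riemann surface, with simply connected fibers and with locally constant sheaves $R^kg_*\Z$, is homotopic to a proper $C^\infty$
submersion that agrees with it outside a neighborhood of the singular fibers. Such a submersion makes $X$ a fiber bundle over $A$ with fiber $F$.
Its pull-back to $\C$ is trivial, so $\tilde X$ is diffeomorphic to $F\times\mathbb R^2$.
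\end{proof}

\begin{remarks}
(a) In Corollary~\ref{cor:main} the cohomology of every covering space of $X$ is finitely generated. Indeed, such a covering is a homotopy fiber
bundle with fiber $F$ over a covering of $A$. Nevertheless every holomorphic 1-form on $X$ has a zero, by the main theorem of \cite{PS}.

(b) Let $k$ be a prime and let $V_k\to V$ be the \'etale covering of a fourfold of Proposition~\ref{prop:V} defined by a homomorphism
$\Lambda^4\to\Z/k$ that is non-zero on each factor. Applying that proposition with $\Bbbk=\C$, we see that $\Z/k$ acts trivially on
$H^*(V_k,\mathbb Q)$. So the fourfolds of general type $V_k$ all have the same Hodge numbers, while their volumes and their groups of
numerically trivial automorphisms are unbounded. This should be compared with the boundedness results for threefolds in \cite{CT} and \cite{JLZ}.
\end{remarks}

\begin{thebibliography}{99}

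\bibitem{Arm} M.~A. Armstrong, {\em The fundamental group of the orbit space of a discontinuous group},
Proc. Cambridge Philos. Soc. {\bf 64} (1968), 299--301.

\bibitem{CT} P.~Cascini, L.~Tasin, {\em On the Chern numbers of a smooth threefold},
Trans. Amer. Math. Soc. {\bf 370} (2018).

\bibitem{CDJ} J.~A. Chen, O.~Debarre, Z.~Jiang, {\em Varieties with vanishing holomorphic Euler characteristic},
J. Reine Angew. Math. {\bf 691} (2014), 203--227.

\bibitem{CHK} B.~Claudon, A.~H\"oring, J.~Koll\'ar, {\em Algebraic varieties with quasi-projective universal cover},
J. Reine Angew. Math. {\bf 679} (2013), 207--221.

\bibitem{CK} M.~Corr\^ea, J.~Koll\'ar, {\em Homology fiber bundles of varieties, that are not topological fiber bundles},
arXiv:2607.05603.

\bibitem{CKSW} M.~Corr\^ea, J.~Koll\'ar, S.~Schreieder, B.~Wang, {\em Invisible singularities in complex algebraic geometry},
arXiv:2608.10973.

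\bibitem{DJL} O.~Debarre, Z.~Jiang, M.~Lahoz, {\em Rational cohomology tori}, with an appendix by W.~Sawin,
Geom. Topol. {\bf 21} (2017), 1095--1130.

\bibitem{EL} L.~Ein, R.~Lazarsfeld, {\em Singularities of theta divisors and the birational geometry of irregular varieties},
J. Amer. Math. Soc. {\bf 10} (1997), 243--258.

\bibitem{FK} J.~Fern\'andez de Bobadilla, J.~Koll\'ar, {\em Homotopically trivial deformations},
J. Singul. {\bf 5} (2012), 85--93.

\bibitem{HS} F.~Hao, S.~Schreieder, {\em Holomorphic one-forms without zeros on threefolds},
Geom. Topol. {\bf 25} (2021), 409--444.

\bibitem{JLZ} Z.~Jiang, W.~Liu, H.~Zhao, {\em On numerically trivial automorphisms of threefolds of general type},
Math. Res. Lett. {\bf 30} (2023).

\bibitem{Kol93} J.~Koll\'ar, {\em Shafarevich maps and plurigenera of algebraic varieties},
Invent. Math. {\bf 113} (1993), 177--215.

\bibitem{Kol07} J.~Koll\'ar, {\em Lectures on resolution of singularities},
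Ann. of Math. Stud. 166, Princeton University Press, 2007.

\bibitem{KP} J.~Koll\'ar, J.~Pardon, {\em Algebraic varieties with semialgebraic universal cover},
J. Topol. {\bf 5} (2012), 199--212.

\bibitem{PS} M.~Popa, C.~Schnell, {\em Kodaira dimension and zeros of holomorphic one-forms},
Ann. of Math. {\bf 179} (2014), 1109--1120.

\bibitem{Reid} M.~Reid, {\em Young person's guide to canonical singularities},
Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46, Amer. Math. Soc., 1987, 345--414.

\bibitem{SW} S.~Schreieder, B.~Wang, {\em Zeros of one-forms and the topology of algebraic maps},
arXiv:2607.15102.

\bibitem{Sum} H.~Sumihiro, {\em Equivariant completion}, J. Math. Kyoto Univ. {\bf 14} (1974), 1--28.

\bibitem{VZ} E.~Viehweg, K.~Zuo, {\em On the isotriviality of families of projective manifolds over curves},
J. Algebraic Geom. {\bf 10} (2001), 781--799.

\end{thebibliography}

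\end{document}
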